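\documentclass[reqno]{amsart}
\usepackage{amssymb,stmaryrd}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\gh}{\hat g}
\newcommand{\af}{\mathfrak a}
\newcommand{\mf}{\mathfrak m}
\newcommand{\vf}{\mathfrak v}
\newcommand{\Tf}{\mathfrak T}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Xc}{\mathcal X}
\newcommand{\nn}{\mathsf n}
\newcommand{\wn}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
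\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Small self-gravitating liquid bodies]{Small self-gravitating liquid bodies:\\ geodesic motion and the Newtonian limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact timelike geodesic segment in a globally hyperbolic vacuum spacetime with non-compact Cauchy surfaces is a limit of world tubes of liquid bodies that solve the free boundary Einstein--Euler equations with a fixed equation of state. More generally, every smooth motion of finitely many Newtonian liquid bodies in the tidal field of the geodesic that satisfies the Taylor sign condition is a limit of rescaled relativistic solutions. On Minkowski space, this gives the Newtonian limit for self-gravitating liquid bodies, and relativistic binaries that complete any prescribed number of orbits.
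\end{abstract}

\maketitle

\section{Introduction}

Local-in-time existence for relativistic liquid bodies in vacuum is known on prescribed spacetimes \cite{Tr,O2,MSW,GL} and with coupling to the Einstein equations \cite{MS,HHM}. The results with gravity give no time of existence that is uniform as the body shrinks or as the speed of light tends to infinity. They therefore leave open the two statements on which relativistic celestial mechanics rests: small bodies move along geodesics, and slowly moving bodies obey Newton's law of gravitation.

In this article we construct solutions that realize both statements. Let $\gamma$ be a timelike geodesic in a vacuum spacetime $(M,\gh)$. Take any smooth motion of finitely many self-gravitating Newtonian liquid bodies in the tidal field of $\gamma$ that satisfies the Taylor sign condition. We show that, for all small $\ep>0$, there is a solution of the free boundary Einstein--Euler equations with the following properties:
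\begin{itemize}
\item the bodies have size $\ep$ and stay within distance $O(\ep)$ of $\gamma$;
\item the metric differs from $\gh$ by $O(\ep)$ in $C^1$;
\item after magnification by $\ep^{-1}$, the fluid motion differs from the Newtonian one by $O(\ep)$ in every $C^m$ norm.
\end{itemize}
This holds on any compact time interval on which the Newtonian motion exists. No symmetry is assumed, and neither the density nor the vorticity has to be small. The precise statement is Theorem \ref{main}. Corollaries \ref{geo} and \ref{binary} apply it to geodesic motion and to binaries.

There are two obstacles. The first is to obtain estimates that hold for $\ep^{-1}$ light crossing times of the bodies, across a free boundary at which the curvature jumps. We reduce the linearized equations to a transmission problem for the metric, one scalar wave equation with an acoustic boundary condition, and ordinary differential equations. In suitable energy norms, the coupling between these is of Volterra type, uniformly in $\ep$.

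The second obstacle is to find initial data. They must satisfy the Einstein constraints and the compatibility conditions at the free boundary, and they must not excite the fast waves. We never construct such data directly. Each step of our iteration solves a linear problem from the past, with a source that is switched on slowly and is corrected so as to respect the Bianchi identity. The data are obtained in the limit.

\subsection{Related and prior work}
Ehlers and Geroch \cite{EG} proved that if bodies obeying the dominant energy condition shrink to a timelike curve while the metrics converge in $C^1$, then the curve is a geodesic. That theorem, like the expansions in \cite{GW}, assumes that a suitable family of solutions exists. Such families were constructed for nonlinear Klein--Gordon solitons of small energy density by Stuart \cite{St} and Yang \cite{Ya}, and for black holes by Hintz \cite{Hi}. Yang notes that the same result is expected for fluids. We know of no earlier construction for a material body with a free boundary.

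The Newtonian limit was established by Rendall \cite{Re} for collisionless matter, and by Oliynyk \cite{O1} for gases of Makino type, whose boundaries fall freely. Miao, Shahshahani and Wu \cite{MSW} treated the limit for a hard phase liquid without gravity.

Several of our tools come from earlier work. Wave equations with acoustic boundary conditions were used for relativistic liquids by Oliynyk \cite{O2}, and transmission problems for the metric by Andersson, Oliynyk and Schmidt \cite{AOS}. Our linearization uses Alinhac's good unknown \cite{Al}, Lagrangian perturbation theory \cite{FS}, and a relativistic form of Goldstein's splitting of a perturbation into a gradient and a transported part \cite{Go}. The iteration is Moser's \cite{Mo}, with an approximate inverse as in \cite{Ze}. Nash--Moser schemes were applied to liquids in \cite{Lin,Tr}, and with norms that measure regularity in slow time in \cite{Hi}. Correcting constraint violations by underdetermined elliptic equations is familiar from \cite{Co}.

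\subsection{Free boundary problem for self-gravitating liquid bodies}
We use units in which the speed of light and Newton's constant are one. A liquid with four-velocity $v$, energy density $\rho$ and pressure $p$ occupies a world tube $\mathcal T$ and has stress-energy tensor $\mathbf T=(\rho+p)v\otimes v+pg$. The equations are
\begin{equation}\label{EE}
\begin{gathered}
\Ric(g)-\tfrac12(\tr_g\Ric(g))g=8\pi\mathbf T\,1_{\mathcal T},\qquad \dv_g\mathbf T=0\ \text{ in }\mathcal T,\\
p=0\ \text{ and $v$ is tangential on the timelike boundary of }\mathcal T.
\end{gathered}
\end{equation}
The metric is required to be $C^{1,1}$, and smooth up to that boundary from each side.

Fix $\hat\rho\in C^\infty([0,\infty))$ with $\hat\rho>0$ and $\hat\rho'>0$, and extend it smoothly to slightly negative arguments. We set
\begin{equation}\label{eos}
p=\ep^2q,\qquad \rho=\hat\rho(\lambda^2q),
\end{equation}
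and treat two regimes at once.
\begin{enumerate}
\item[(I)] $\lambda=\ep$, with limit $\lambda_0=0$. The equation of state $\rho=\hat\rho(p)$ is independent of $\ep$, so we are considering small bodies of a fixed material.
\item[(II)] $\lambda=\lambda_0=1$. After lengths are magnified by $\ep^{-1}$, this is the usual Newtonian limit with speed of light $\ep^{-1}$.
\end{enumerate}

Let $\gamma$ be parametrized by proper time and defined near $[0,T]$. In a parallel orthonormal frame of $\dot\gamma^\perp$, the Jacobi equation reads $\ddot x=-E(t)x$. The tidal matrix $E$ is symmetric, and it is trace free in vacuum.

\begin{Def}\label{newt}
Let $\Omega\subset\mathbb R^3$ be a bounded open set with smooth boundary and outward unit normal $\nu$. It need not be connected. A \emph{Newtonian motion} is a smooth family of embeddings $\eta_0(t,\cdot):\overline\Omega\to\mathbb R^3$ with $\eta_0(0,y)=y$, together with a smooth function $q_0(t,y)$, both defined for $t$ in an open interval containing $[0,T]$, such that the following hold with $\varrho=\hat\rho(\lambda_0^2q_0)$. The function $\mf_0=\varrho\det\nabla\eta_0$ is independent of $t$, and
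\begin{gather}
\pa_t^2\eta_0+\varrho^{-1}(\nabla\eta_0)^{-\mathsf T}\nabla q_0=-(\nabla U)\circ\eta_0-E\eta_0,\qquad U(t,z)=-\int_\Omega\frac{\mf_0(y)\,dy}{|z-\eta_0(t,y)|},\label{EP}\\
q_0>0\ \text{ in }\Omega,\qquad q_0=0\ \text{ and }\ -\pa_\nu q_0>0\ \text{ on }\pa\Omega.\label{taylor}
\end{gather}
\end{Def}

These are the Euler--Poisson equations with a tidal force, incompressible in regime (I) and compressible in regime (II). The last inequality is the Taylor sign condition.

\subsection{Overview}
Section \ref{prelim} fixes coordinates and norms. In Section \ref{lag} we write \eqref{EE} as an equation $\Fc(u)=0$ and show that a Newtonian motion solves it up to $O(\ep)$. The linearized evolution equations are solved in Section \ref{lin}, and the gauge constraint is treated in Section \ref{con}. Section \ref{exist} contains the main theorem and its corollaries. The linear estimates are proved in Appendices \ref{ell} and \ref{wave}.

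\section{Preliminaries}\label{prelim}

Throughout, $(M,\gh)$ is a smooth, connected, oriented, globally hyperbolic $4$-dimensional spacetime with $\Ric(\gh)=0$ and non-compact Cauchy surfaces. The geodesic $\gamma$ and a Newtonian motion are fixed. Greek indices run from $0$ to $3$ and Latin indices from $1$ to $3$.

\subsection{The background}

\begin{lem}\label{split}
There is a splitting $M=\mathbb R\times\Sigma_0$ into Cauchy surfaces with $\gh=-N^2dt^2+\gh_t$, and there are coordinates $x$ centred at a point $o\in\Sigma_0$, such that for $t$ near $[0,T]$
\begin{equation}\label{fermi}
\gamma(t)=(t,o),\qquad N^2=1+E_{ij}(t)x^ix^j+O(|x|^3),\qquad \gh_{ij}=\delta_{ij}+O(|x|).
\end{equation}
\end{lem}
\begin{proof}
By \cite{BS} there is a smooth surjection $t_1:M\to\mathbb R$ with timelike gradient whose level sets are Cauchy surfaces. Reparametrize it so that $t_1(\gamma(s))=s$ near $[0,T]$. Let $(t_F,x_F)$ be Fermi coordinates along $\gamma$, so that $t_F-t_1=O(|x_F|)$. Put
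\[
t=t_1+\theta_1(t_F)\theta_2(x_F)(t_F-t_1).
\]
Here $\theta_1$ is a cutoff equal to $1$ near $[0,T]$, and $\theta_2$ is a logarithmic cutoff equal to $1$ near $0$, with small support and with $|x_F||d\theta_2|$ small. Then $dt$ is close to a convex combination of $dt_1$ and $dt_F$, and so is timelike. Since $t=t_1$ outside a compact set, the level sets of $t$ are Cauchy surfaces.

The flow of $\operatorname{grad}t/\gh(dt,dt)$ gives the splitting. Near $\gamma$ this vector field is $\pa_{t_F}+O(|x_F|^2)$, so the transported coordinates satisfy $x=x_F+O(|x_F|^2)$. Now \eqref{fermi} follows from the expansion of $\gh$ in Fermi coordinates.
\end{proof}

Fix an arbitrary compact neighbourhood $K\subset\Sigma_0$ of $o$.

\begin{lem}\label{local}
There is an open neighbourhood $\Sigma'$ of $K$ that embeds as a non-dense open subset of a closed, connected, oriented manifold $\Sigma$, with the following properties. The metric $\gh$ extends from $\mathbb R\times\Sigma'$ to a metric $-N^2dt^2+\gh_t$ on $\mathbb R\times\Sigma$. There is a $\tau\in C^\infty(\Sigma)$ with spacelike graph such that $\tau>T$ on $K$ and $\tau<-1$ outside a compact subset of $\Sigma'$.
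\end{lem}
\begin{proof}
The set $J^-(\{T+1\}\times K)\cap\{t\ge-2\}$ is compact, so it lies over a precompact open set $\Sigma'$. Let $\Sigma$ be the double of a compact connected smooth domain containing $\overline{\Sigma'}$ in its interior, and extend $N$ and $\gh_t$.

Widen the light cones by replacing $N$ with $(1+c)N$, where $c>0$. Let $\tau_1(x)$ be the maximum of $-2$ and the latest time at which $(t,x)$ lies in the widened causal past of $\{T+1\}\times K$. For small $c$, the Arzel\`a--Ascoli theorem shows that $\tau_1=-2$ outside a compact subset of $\Sigma'$. The function $\tau_1$ is Lipschitz, and $(1+c)N|d\tau_1|\le1$ almost everywhere on its graph. Mollifying $\tau_1$ gives $\tau$.
\end{proof}

Choose $s_*\in(0,\frac12)$ so small that the graphs of $\tau+s$, $0\le s\le s_*$, are spacelike, and that \eqref{fermi} and the Newtonian motion are available on $I=[-s_*,T]$. One more restriction on $s_*$, depending only on $\gh$, is made in Lemma \ref{divlem}. For $0\le s\le s_*$ set
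\[
W_s=\{(t,x)\in I\times\Sigma:\ -s\le t\le\tau(x)+s\}.
\]
Then $[0,T]\times K\subset W_s\subset I\times\Sigma'$.

\subsection{Derivatives}
Oriented $3$-manifolds are parallelizable. We fix a frame $e_a$ on $\Sigma$ that equals $\pa/\pa x^a$ near $o$, put $e_0=\pa_t$, and identify tensors with their components in this frame. Set
\[
D=(D_\alpha)=(\ep e_\alpha),\qquad \nabla=(D_1,D_2,D_3),\qquad \db=(\pa_t,\nabla).
\]
Near $o$ we use the coordinates $y=x/\ep$, in which $\nabla=\pa/\pa y$. On all of $\Sigma$, $dy$ denotes the volume form dual to the $D_a$, and $L^2$ norms refer to $dy$ unless stated otherwise. We write
\[
\Div X=D_0X^0+\dv_{dy}(X^aD_a).
\]

By isotopy extension, $\eta_0$ extends to a smooth family of diffeomorphisms of $\mathbb R^3$ that equal the identity outside a compact subset of an open ball $B\supset\overline\Omega$. For small $\ep$ we regard $B$ as a subset of $K$ via $x=\ep y$. Put $\Gamma=I\times\pa\Omega$. A function is \emph{piecewise smooth} if it is smooth up to $\Gamma$ from each side. Its jump, inside minus outside, is written $[z]$. Equations containing $\Div$ are meant in the sense of distributions.

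\subsection{Norms and constants}
For piecewise smooth $z$ let
\[
\|z\|_m=\sum_{j\le m}\|\db^jz\|_{L^2((I\times\Sigma)\setminus\Gamma)}.
\]
Functions on $I\times\Omega$ are extended by zero. An indicator function inside a norm only restricts the domain of integration. Implicit constants may depend on $m$ and on the objects fixed above, but never on $\ep$. Both sides of $\Gamma$ have uniformly bounded geometry for the frame $\db$, so the Sobolev, interpolation and Moser inequalities hold uniformly.

We abbreviate
\[
D^{(2)}z=(D^2z,\ep Dz,\ep^2z),\qquad \nabla^{(2)}z=(\nabla^2z,\ep\nabla z,\ep^2z).
\]
The Sobolev inequality on $\Sigma$ scales to
\begin{equation}\label{sob}
\|z\|_{L^2(B)}\lesssim\|z\|_{L^6(\Sigma)}\lesssim\|(\nabla z,\ep z)\|_{L^2(\Sigma)},\qquad z\in H^1(\Sigma).
\end{equation}
If $H$ is $C^1$ and piecewise smooth, we may apply this to $\pa_t^j(DH,\ep H)$ and obtain
\begin{equation}\label{sob2}
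\|1_B(DH,\ep H)\|_m\lesssim\|D^{(2)}H\|_m.
\end{equation}
The same holds at each fixed time, and for any other ball of the same radius.

\section{The Lagrangian formulation}\label{lag}

\subsection{Primary fields}
The unknown is $u=(H,\eta,q)$, where $H$ is a symmetric $4\times4$ matrix. The Newtonian motion determines
\[
u_0=(H_0,\eta_0,q_0),\qquad (H_0)_{\alpha\beta}=-2\theta_0(\ep y)\,U(t,\eta_0(t,y))\,\delta_{\alpha\beta}.
\]
Here $\theta_0$ is a fixed cutoff, equal to $1$ near $o$ and supported where $e_a=\pa/\pa x^a$. The function $U\circ\eta_0$ solves an elliptic transmission problem that depends smoothly on $t$, so $H_0$ is $C^1$ and piecewise smooth.

Let $\Xc$ be the space of triples $u'=(H',\eta',q')$ in which $H'$ is $C^1$ and piecewise smooth on $I\times\Sigma$, the functions $\eta',q'$ are smooth on $I\times\overline\Omega$, and $q'=0$ on $\Gamma$. A fixed linear extension operator extends $\eta'$ smoothly, with compact support in $B$. We use the norms
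\[
|u'|_m=\|(D^{(2)}H',\eta',q')\|_m.
\]

For $u\in u_0+\Xc$ near $u_0$, let $\phi(t,y)=(t,\ep\eta(t,y))$ on $I\times B$, and let $\phi$ be the identity elsewhere. This is a smooth diffeomorphism of $I\times\Sigma$. We define
\[
g=\gh+h,\qquad h=\ep^2H\circ\phi^{-1},\qquad \mathcal T=\phi(I\times\Omega).
\]
We let $v$ be the unit vector along $\pa_t\phi$, and we define $p$ and $\rho$ by \eqref{eos}. The boundary conditions in \eqref{EE} then hold automatically.

Components of tensors are composed with $\phi$ without change of notation. A bar denotes the tensorial pull-back by $\phi$, written in the coordinates $(t,y)$. On $B$ the vector fields $\ep e_\alpha$ pull back to
\begin{equation}\label{Dt}
\tilde D_i=((\nabla\eta)^{-1})^a_i\nabla_a,\qquad \tilde D_0=\ep(\pa_t-\pa_t\eta^i\tilde D_i),
\end{equation}
and elsewhere $\tilde D=D$. Writing $\tilde D_\alpha=\mathsf P_\alpha^\beta D_\beta$, we put
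\[
J=\det\nabla\eta\quad(J=1\text{ off }B),\qquad A^{\alpha\beta}=J\,\mathsf P^\alpha_\gamma\mathsf P^\beta_\delta\, g^{\gamma\delta}.
\]

\subsection{Coefficients}
A \emph{coefficient} is a piecewise smooth function that, on each of $\Omega$, $B\setminus\Omega$ and $\Sigma\setminus B$, is a fixed smooth function of $\ep\ge0$, of $(t,x)$, of $y$ when $y\in B$, and of finitely many $\db$-derivatives of
\begin{equation}\label{list}
D^{(2)}H,\qquad (DH,\ \ep H,\ \eta)\ \text{ on }B,\qquad q\ \text{ on }\Omega.
\end{equation}
Note that $H$ itself is not on this list. The letter $\af$ denotes any coefficient, and $\af\cdot(z_1,z_2,\dots)$ denotes a linear combination of the $z_i$ with coefficients as factors. The components of $h$ and of its first two derivatives are $\ep^2H$, $\ep\tilde DH$ and $\tilde D^2H$, so they are coefficients. Piola's identity gives
\begin{equation}\label{piola}
J\tilde D_\alpha X^\alpha=\Div(J\mathsf PX)+\ep\af\cdot X.
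\end{equation}

All derivatives of \eqref{list} are uniformly bounded when $u=u_0$, and only finitely many coefficients occur below. By \eqref{sob2} and the calculus inequalities, there is therefore an integer $d_0$ with the following property. Put $d=d_0+20$ and
\[
\Uc=\{u\in u_0+\Xc:\ |u-u_0|_{2d}<c_*\},\qquad \ell_i=1+|u-u_0|_{i+d_0},
\]
where $c_*$ is small and fixed. Then for $u\in\Uc$ and small $\ep$,
\begin{equation}\label{coef}
\|\af\|_{C^{i+2}}\lesssim\ell_i,\qquad \ell_i\ell_j\lesssim\ell_{i+j},\qquad \|\delta\af\|_{C^1}\lesssim|\delta u|_d.
\end{equation}
The $C^i$ norms refer to $\db$ on each side of $\Gamma$, and $\delta\af$ is the variation of $\af$ in the direction $\delta u\in\Xc$. From now on $u\in\Uc$, and implicit constants are independent of $u$.

To keep track of tame estimates, we use the weighted norms
\[
\wn{z}_{m,t}=\sum_{j\le m}\ell_{m-j}\sup_{t'\le t}\|\db^jz(t')\|_{L^2(\Sigma\setminus\pa\Omega)},\qquad \wn z_m=\wn z_{m,T}.
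\]
By \eqref{coef} and interpolation,
\begin{equation}\label{tame}
\wn{\af z}_{m,t}\lesssim\wn z_{m,t},\qquad \|z\|_m\lesssim\wn z_m\lesssim\|z\|_{m+1}+\ell_m\|z\|_1.
\end{equation}

\subsection{The equations}
Let $\nabla^g$ be the Levi-Civita connection of $g$. The wave gauge form is
\[
\Upsilon_\alpha=g_{\alpha\beta}g^{\gamma\delta}(\nabla^g-\nabla^{\gh})^\beta_{\gamma\delta}.
\]
As usual,
\begin{equation}\label{red}
\mathcal R(h):=-2\Ric(g)+2\Ric(\gh)+2\nabla^g_{(\alpha}\Upsilon_{\beta)}=g^{\gamma\delta}e_\gamma e_\delta h+\mathcal Q(t,x,h,eh),
\end{equation}
with $\mathcal Q$ smooth and $\mathcal Q(t,x,0,0)=0$. We write $S^\dagger=S-\frac12(\tr_gS)g$ and $\Theta=16\pi\mathbf T^\dagger$. In the liquid we define
\begin{gather*}
w=\int_0^q\frac{dq'}{\hat\rho(\lambda^2q')+\ep^2q'},\qquad V=e^{\ep^2w}v,\qquad G=(\rho+p)e^{-2\ep^2w},\\
\vf=\ep^{-3}|\det\bar g|^{1/2},\qquad \mf=G\vf V^0,\qquad \omega=\ep^{-2}d\bar V.
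\end{gather*}
Then $\mathbf T=GV\otimes V+pg$ and $dp=-\frac12G\,d(g(V,V))$, so
\begin{equation}\label{divT}
\dv_g\mathbf T=\dv_g(GV)\,V+G\,i_VdV=\vf^{-1}(\pa_t\mf)V+\ep^2GV^0\omega_{0a}\,dy^a.
\end{equation}
We now set $\Fc(u)=(R,\Cc,F)$, where
\begin{equation}\label{Fdef}
R=\mathcal R(h)+\Theta1_\Omega,\qquad \Cc=\ep^{-1}\Upsilon,\qquad F_0=\mf-\mf_0,\qquad F_a=\omega_{0a}.
\end{equation}
If $\Fc(u)=0$ on $W_0$, then \eqref{EE} holds there. For piecewise smooth triples $r=(R,\Cc,F)$ with $\Cc$ continuous, we put
\[
|r|_m=\|(R,D\Cc,\ep\Cc,F)\|_m.
\]
We write $|r|_{m,s}$ for the same norm taken over $W_s$.

\begin{lem}\label{approx}
The functions $R$, $D\Cc$, $\ep\Cc$, $F$ and $\omega$ are coefficients. For $u,u+u'\in\Uc$ and $u''\in\Xc$,
\begin{gather}
|\Fc(u)|_m\lesssim\ep+|u-u_0|_{m+d},\label{N1}\\
|\Fc'(u)u''|_0\lesssim|u''|_d,\qquad |\Fc(u+u')-\Fc(u)-\Fc'(u)u'|_0\lesssim|u'|_d^2.\label{N2}
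\end{gather}
\end{lem}
\begin{proof}
The claim for $R$, $F_0$, $\ep\Cc=\Upsilon$ and $\tilde D\Cc=e\Upsilon$ is immediate. For $\omega$, put $\dot\eta=\pa_t\eta$ and $\bar N^2=-\bar g_{00}$. By \eqref{fermi},
\begin{equation}\label{Vbar}
\begin{gathered}
\bar N^2=1+\ep^2\bigl(E\eta\cdot\eta+\ep\af-H_{00}-2\ep H_{0i}\dot\eta^i-g_{ij}\dot\eta^i\dot\eta^j\bigr),\\
\bar V_0=-e^{\ep^2w}\bar N,\qquad \bar V_a=\ep^2e^{\ep^2w}\bar N^{-1}(\ep H_{0j}+g_{ij}\dot\eta^i)\nabla_a\eta^j.
\end{gathered}
\end{equation}
Thus $\bar N=1+\ep\af$, and $\ep^{-2}\nabla\bar V_0$ and $\ep^{-2}\bar V_a$ are coefficients. Hence so is $\omega$. Taylor's formula, \eqref{sob2} and the calculus inequalities now give \eqref{N2} and $|\Fc(u)-\Fc(u_0)|_m\lesssim|u-u_0|_{m+d}$.

It remains to show that $|\Fc(u_0)|_m\lesssim\ep$. On the support of $\theta_0$, write $z\in O_k$ if $|\pa_t^j\nabla^lz|\lesssim\langle y\rangle^{-k-l}$ off $\Gamma$ for all $j,l$. Then $H_0\in O_1$ and $\ep O_k\subset O_{k+1}$. The metric $g$ differs from the Minkowski metric by an element of $\ep O_{-1}$, and $\tilde D_0O_k\subset\ep O_k$. Since $\Delta U=4\pi\varrho$ in the bodies and $\Delta U=0$ outside, \eqref{red} gives
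\[
\mathcal R_{\alpha\beta}\in-8\pi\varrho\,\delta_{\alpha\beta}1_\Omega+\ep O_2.
\]
As $\Theta_{\alpha\beta}=8\pi\varrho\,\delta_{\alpha\beta}+O(\ep)$, we get $R\in\ep O_2$.

The Minkowski trace of $H_0$ is $-4\theta_0U$. Hence the leading term $\tilde D_jH_{ji}-\frac12\tilde D_i\tr H$ of $\Cc_i$ vanishes, and $\Cc\in\ep O_1$. So $R$, $D\Cc$ and $\ep\Cc$ lie in $\ep O_2$, and $\langle y\rangle^{-2}$ is square integrable.

Finally $F_0=O(\ep)$, and by \eqref{Vbar} and \eqref{EP},
\[
F_a=\pa_t(\dot\eta_0\cdot\nabla_a\eta_0)+\varrho^{-1}\nabla_aq_0+\nabla_a\bigl(U\circ\eta_0+\tfrac12E\eta_0\cdot\eta_0-\tfrac12|\dot\eta_0|^2\bigr)+O(\ep)=O(\ep).
\]
Both bounds hold with all derivatives.
\end{proof}

\section{The linearized evolution equations}\label{lin}

In this section we invert the linearization of $(R,F)$, up to an error that is bilinear in the solution and in $\Fc(u)$.

\begin{prop}\label{linprop}
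Let $-s_*<t_0\le0$, and let $\tilde R,\tilde F$ be piecewise smooth and vanish for $t\le t_0$. There is a $\delta u\in\Xc$, vanishing for $t\le t_0$, such that $\delta R=\tilde R+R^\sharp$ and $\delta F=\tilde F+F^\sharp$, where
\[
|\delta u|_m\lesssim\wn{(\tilde R,\tilde F)}_{m+5},\qquad \|(R^\sharp,F^\sharp)\|_2\lesssim|\delta u|_d\,\|1_{[t_0,T]\times B}(R,F)\|_d.
\]
\end{prop}
\begin{proof}
We first allow $\delta H$ to be merely continuous and piecewise smooth, and compute all variations off $\Gamma$. We use the good unknowns
\[
\xi=(\nabla\eta)^{-1}\delta\eta,\qquad k=\delta H-\xi\cdot\nabla H.
\]
The variation of $g$ at a fixed spacetime point is $\ep^2k$. Hence $\delta\bar g=L_\xi\bar g+\ep^2\bar k$, where $L_\xi$ is the Lie derivative.

\medskip\noindent\underline{Variation of the fluid equations:}
Regard
\[
\mathcal J^\alpha=G\vf\,\bar g^{\alpha\beta}\bar V_\beta\quad\text{and}\quad w=\frac1{2\ep^2}\log(-\bar g^{\alpha\beta}\bar V_\alpha\bar V_\beta)
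\]
as functions of $(\bar g,\bar V)$, with $G$ a function of $w$. They transform as a vector density and a scalar. At $u$ we have $\mathcal J=\mf\,\pa_t$.

We look for a variation of the form $\delta\bar V=L_\xi\bar V+\ep^2\vartheta$, where
\begin{equation}\label{ansatz}
\vartheta=d\psi+\kappa\,dt+\zeta_a\,dy^a,\qquad \kappa=\frac{k(V,V)}{2V^0}.
\end{equation}
By covariance, such a variation produces
\begin{equation}\label{varJ}
\delta\mathcal J^0=\nabla_a(\mf\xi^a)+j^0,\qquad \delta\mathcal J^a=-\mf\,\pa_t\xi^a+j^a,\qquad \delta w=\xi\cdot\nabla w+\sigma,
\end{equation}
where $j$ and $\sigma$ are the variations caused by $(\ep^2\bar k,\ep^2\vartheta)$. The choice of $\kappa$ removes $k$ from $\sigma$:
\[
\sigma=e^{-2\ep^2w}\bigl(\tfrac12k(V,V)-V^0\vartheta_0\bigr)=-e^{-2\ep^2w}V^0\pa_t\psi.
\]
Since $d\log G/dw=\lambda^2\hat\rho'-\ep^2$, we find
\[
j^0=(\lambda^2\hat\rho'-\ep^2)\mf\sigma+\ep^2G\vf\,\bar g^{0\beta}\vartheta_\beta+\ep^2\af\cdot k,\qquad j^a=\ep^2G\vf\,\bar g^{a\beta}\vartheta_\beta+\ep\af\cdot k.
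\]
On $B$ we have $g^{0i}=\ep\af$, so $\bar g^{00}$, $\bar g^{0a}$ and $\ep^2\bar g^{ab}$ are coefficients. With $D^\lambda=(\lambda\pa_t,\nabla)$, it follows that
\begin{equation}\label{jform}
(\lambda^{-1}j^0,j^a)=\mathcal AD^\lambda\psi+\af\cdot(\zeta,\ep k),
\end{equation}
where $\mathcal A$ is the symmetric matrix of coefficients
\begin{gather*}
\mathcal A^{00}=-G\vf\Bigl(\hat\rho'(v^0)^2-\frac{\ep^2}{\lambda^2}\bigl((v^0)^2+g^{00}\bigr)\Bigr),\\
\mathcal A^{0a}=\frac{\ep^2}\lambda G\vf\,\bar g^{0a},\qquad \mathcal A^{ab}=\ep^2G\vf\,\bar g^{ab}.
\end{gather*}
As $(v^0)^2+g^{00}=O(\ep)$, the entry $\mathcal A^{00}$ is uniformly negative. The block $\mathcal A^{ab}$ is uniformly positive definite.

The covector $\bar V$ is determined from $u$ by the four conditions $\mathcal J^a=0$ and $w=w(q)$, whose linearization in $\bar V$ is injective. So if \eqref{varJ} gives $\delta\mathcal J^a=0$, and we define $\delta q=(\rho+p)\delta w$, then the ansatz is the true variation of $\bar V$. In that case $\delta\omega=d(\vartheta+i_\xi\omega)$, and therefore
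\begin{equation}\label{varF}
\delta F_0=\nabla_a(\mf\xi^a)+j^0,\qquad \delta F_a=\pa_t(\zeta_a+\xi^b\omega_{ba})-\nabla_a\kappa+\nabla_a(\xi^bF_b).
\end{equation}
Since $w=0$ on $\Gamma$, the condition $\delta q=0$ on $\Gamma$ reads
\begin{equation}\label{bc}
\mf\,\xi\cdot\nu+b\,\pa_t\psi=0,\qquad b=\frac{\mf\,e^{-2\ep^2w}V^0}{-\pa_\nu w}.
\end{equation}
By \eqref{taylor}, $b$ is bounded above and below by positive constants.

\medskip\noindent\underline{Variation of the reduced Einstein equations:}
Let $\Lc k=\mathcal R'(h)[\ep^2k]$. By \eqref{red} and \eqref{piola},
\begin{equation}\label{Lform}
J\Lc k=\Div(ADk)+\ep\af\cdot(Dk,\ep k).
\end{equation}
Write $J\Theta=\mf\Tf$. Then $\Tf$ is a smooth function of $t$, $\ep\eta$, $\ep\pa_t\eta$, $\ep^2H$, $\ep^2w$ and $p/(\rho+p)$. Hence
\begin{equation}\label{varT}
\delta\Tf=\ep\af\cdot(\xi,\pa_t\xi,\ep k,\lambda\pa_t\psi).
\end{equation}
Off $\Gamma$ we have $\delta R=\Lc k+\xi\cdot\nabla R+(\delta\Theta-\xi\cdot\nabla\Theta)1_\Omega$. Since $\delta J=\nabla_a(J\xi^a)$, this becomes
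\begin{equation}\label{varR}
J\delta R=J\Lc k+\bigl(-\nabla_a(J\Theta\xi^a)+\Tf\,\delta F_0+\mf\,\delta\Tf\bigr)1_\Omega+J\xi\cdot\nabla R.
\end{equation}

\medskip\noindent\underline{Removal of $\tilde R$:}
Lemma \ref{wavelem} gives a solution of $\Lc k_1=\tilde R$, vanishing for $t\le t_0$, with
\[
\wn{(\ep Dk_1,\ep^2k_1)}_m\lesssim\wn{\tilde R}_m.
\]
It is $C^1$, because $A$ and the conormal derivative of $k_1$ are continuous across $\Gamma$.

Let $\mathbf L_1=\Delta_{\gh_t}-1+(g^{ab}-\gh^{ab})e_ae_b$, acting on each component. This operator is uniformly invertible from $H^2(\Sigma)$ to $L^2(\Sigma)$ in the unscaled norms. By \eqref{sob}, the pull-back of $\ep^2\mathbf L_1$ satisfies the hypotheses of Lemma \ref{elllem}. Every second order term of $\Lc-\ep^2\mathbf L_1$ contains $\tilde D_0$, which carries a factor $\ep$ by \eqref{Dt}. Thus
\[
\ep^2\mathbf L_1k_1=\tilde R+\af\cdot(\ep\db Dk_1,\ep Dk_1,\ep^2k_1).
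\]
Lemma \ref{elllem} and \eqref{sob2} now give
\begin{equation}\label{k1}
\wn{D^{(2)}k_1}_m+\wn{1_B(Dk_1,\ep k_1)}_m\lesssim\wn{\tilde R}_{m+1}.
\end{equation}

\medskip\noindent\underline{The coupled system:}
Put $k=k_1+k_2$, and let $j$ and $\delta\Tf$ stand for the expressions \eqref{jform} and \eqref{varT}. We solve
\begin{align}
\mf\,\pa_t\xi^a=j^a,\qquad \pa_t(\zeta_a+\xi^b\omega_{ba})&=\nabla_a\kappa+\tilde F_a&&\text{in }I\times\Omega,\label{s1}\\
\pa_tj^0+\nabla_a(j^a+\xi^a\pa_t\mf)&=\pa_t\tilde F_0&&\text{in }I\times\Omega,\label{s2}\\
\nu_a(j^a+\xi^a\pa_t\mf)+\pa_t(b\,\pa_t\psi)&=0&&\text{on }\Gamma,\label{s3}\\
J\Lc k_2-\nabla_a(J\Theta\xi^a1_\Omega)&=-(\Tf\tilde F_0+\mf\,\delta\Tf)1_\Omega&&\text{in }I\times\Sigma,\label{s4}
\end{align}
with all unknowns vanishing for $t\le t_0$. The last equation holds in the sense of distributions.

Let $\mathcal N_m(t)=\Ec_m[\psi](t)+\Ec_m[k_2](t)$, with the energies of Lemma \ref{wavelem}. Since $V^\alpha=\delta^\alpha_0+\ep\af$, we have $\nabla\kappa=\af\cdot(\nabla k,\ep k)$. For given $(\psi,k_2)$, \eqref{s1} is a linear system of ordinary differential equations for $(\xi,\zeta)$. By \eqref{k1} and Gronwall's inequality, its solution satisfies
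\[
\wn{(\xi,\zeta,\pa_t\xi,\pa_t\zeta)}_{m,t}\lesssim\mathcal N_m(t)+\wn{(\tilde R,\tilde F)}_{m+1}.
\]
The problem \eqref{s2}--\eqref{s3} is case (L) of Lemma \ref{wavelem}, with
\[
\mathsf M=\af\cdot(\xi,\zeta,\ep k),\qquad P=\pa_t\tilde F_0,\qquad f=0.
\]
Note that $\pa_t(\ep k)=D_0k$. Equation \eqref{s4} is case (G), with
\[
\mathsf M=\af\cdot\xi1_\Omega,\qquad P=\af\tilde F_01_\Omega,\qquad f=\af\cdot(\xi,\pa_t\xi,\ep k,\lambda\pa_t\psi)1_\Omega.
\]
If we compute these sources from a given $(\psi,k_2)$ and solve the two wave equations, the new pair satisfies
\[
\mathcal N^{\rm new}_m(t)\lesssim\int_{t_0}^t\mathcal N_m(t')\,dt'+\wn{(\tilde R,\tilde F)}_{m+2}.
\]
Differences obey the same bound without the last term. So Picard iteration converges for every $m$, and yields a piecewise smooth solution with
\begin{equation}\label{Nm}
\mathcal N_m(T)+\wn{(\xi,\zeta)}_m\lesssim\wn{(\tilde R,\tilde F)}_{m+2}.
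\end{equation}

By the first equation of \eqref{s1}, $\delta\mathcal J^a=0$ and $j^a+\xi^a\pa_t\mf=\pa_t(\mf\xi^a)$. Integrating \eqref{s2} and \eqref{s3} in time therefore gives $\delta F_0=\tilde F_0$ and \eqref{bc}. We define $\delta\eta=(\nabla\eta)\xi$ on $\Omega$, and extend it, and with it $\xi$, to $B$. We define $\delta q$ as above and put $\delta H=k+\xi\cdot\nabla H$. By \eqref{varF} and \eqref{varR},
\[
\delta R=\tilde R+\xi\cdot\nabla R,\qquad \delta F_0=\tilde F_0,\qquad \delta F_a=\tilde F_a+\nabla_a(\xi^bF_b).
\]

\medskip\noindent\underline{Restoring $C^1$ regularity:}
Let $A^{\nu\nu}=A^{ab}\nu_a\nu_b$. Equation \eqref{s4} and the definition of $R$ give
\[
A^{\nu\nu}[\pa_\nu k]=J\Theta\,\xi\cdot\nu,\qquad J[R]=A^{\nu\nu}[\pa_\nu^2H]+J\Theta.
\]
Hence
\[
[\pa_\nu\delta H]=[\pa_\nu k]+(\xi\cdot\nu)[\pa_\nu^2H]=(\xi\cdot\nu)J[R]/A^{\nu\nu}.
\]
Extend this jump constantly along normals, and multiply it by $1_\Omega$, by the signed distance to $\pa\Omega$ and by a cutoff to a collar. Call the result $H^\sharp$. After replacing $\delta H$ by $\delta H-H^\sharp$, we have $\delta u\in\Xc$.

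The errors $R^\sharp,F^\sharp$ consist of $\xi\cdot\nabla R$, $\nabla(\xi^bF_b)$ and the variation of $(R,F)$ in the direction $(-H^\sharp,0,0)$. Each is bilinear in $\xi$ and $(R,F)$ and is supported in $[t_0,T]\times B$. This gives the second estimate. The first follows from \eqref{k1}, \eqref{Nm}, \eqref{tame} and the trace theorem.
\end{proof}

\section{Constraint propagation}\label{con}

It remains to control the gauge form $\Cc$. The contracted Bianchi identity holds in distributions for $C^{1,1}$ metrics. Because of the boundary conditions, $\dv_g(\mathbf T1_{\mathcal T})$ has no surface term. Taking the divergence of $R^\dagger$, we obtain
\begin{equation}\label{bianchi}
\Box_g\Upsilon+\Ric(g)\Upsilon-\dv_gR^\dagger+16\pi(\dv_g\mathbf T)1_\Omega=0\quad\text{on }I\times\Sigma'.
\end{equation}
By \eqref{divT}, $\dv_g\mathbf T=\af\cdot(\pa_tF_0,F_a)$. Multiplying the left side of \eqref{bianchi} by $\ep J$ thus defines a linear operator on triples $r=(R,\Cc,F)$. By \eqref{piola} it has the form
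\begin{equation}\label{Bform}
\Bc(u)r=\Div(AD\Cc+\af\cdot R)+\ep\af\cdot(D\Cc,\ep\Cc,R,F,\pa_tF),
\end{equation}
and \eqref{bianchi} says that
\begin{equation}\label{BF}
\Bc(u)\Fc(u)=0\quad\text{on }I\times\Sigma',\ \text{ for all }u\in\Uc.
\end{equation}
Cutting off $\Fc(u)$ in time destroys this identity. The next lemma allows us to repair it.

\begin{lem}\label{divlem}
Let $Y$ be a piecewise smooth vector field that vanishes for $t$ outside an interval $I'\subset[-s_*,0]$. There is a continuous, piecewise smooth symmetric tensor $S$, vanishing for $t\notin I'$, such that $\dv_gS=Y$ on $I\times\Sigma'$ and $\wn S_m\lesssim\wn Y_{m+1}$.
\end{lem}
\begin{proof}
We work first in the unscaled spacetime variables. Let $\nn$ be the future unit normal to the slices of constant $t$, let $\Pi=g+\nn\otimes\nn$, and let $\mathsf D$ be the connection of the slices. For a function $\varphi$ and a vector field $X$ tangent to the slices, put
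\[
S=\nn\otimes\mathsf D\varphi+\mathsf D\varphi\otimes\nn-\nn(\varphi)\Pi+\varphi\,\mathsf s+2\mathsf D_{(a}X_{b)}-(\mathsf D_cX^c)\Pi.
\]
In the divergence of the first three terms, the mixed derivatives $\nabla^g_\nn\mathsf D\varphi$ and $\mathsf D(\nn\varphi)$ cancel to leading order. What is left has the form
\[
(\Delta_\Pi\varphi)\nn+\nn(\varphi)\beta+(\text{terms linear in }\mathsf D\varphi),
\]
where $\beta$ depends only on $g$ and its first derivatives. We choose
\[
\mathsf s=-\nn\otimes\beta-\beta\otimes\nn-g(\beta,\nn)\,\nn\otimes\nn.
\]
Then $\mathsf s(\nn,\cdot)=\beta$, so $\dv_g(\varphi\mathsf s)=-\nn(\varphi)\beta+\mathsf s(\mathsf D\varphi,\cdot)+\varphi\dv_g\mathsf s$. The divergence of the terms containing $X$ is $\Delta_\Pi X$ plus lower order terms without time derivatives of $X$.

Thus all time derivatives of $(\varphi,X)$ cancel. The normal and tangential parts of $\dv_gS$ are $\mathbf L_g(t)(\varphi,X)$, where $\mathbf L_g(t)$ is an operator on $\Sigma$ with scalar principal part $\Pi^{ab}e_ae_b$. Second derivatives of $g$ occur only in its zeroth order term, and they occur linearly.

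The smooth operator $\mathbf L_{\gh}(0):H^2\to L^2$ has index zero. Let $z_i$ and $z_i^*$ be bases of its kernel and of the kernel of its adjoint. Aronszajn's theorem \cite{Ar} states that a solution of $|\Delta z|\lesssim|z|+|dz|$ on a connected manifold that vanishes on an open set vanishes identically. Fix a nonzero bump function $\theta\ge0$ supported in $\Sigma\setminus\overline{\Sigma'}$. The Gram matrices $\langle\theta z_i,z_j\rangle$ and $\langle\theta z_i^*,z_j^*\rangle$ are then positive definite. Put
\[
\mathbf Kz=\sum_i\langle z,\theta z_i\rangle\,\theta z_i^*.
\]
If $(\mathbf L_{\gh}(0)+\mathbf K)z=0$, pairing with the $z_j^*$ gives $\langle z,\theta z_i\rangle=0$ for all $i$. Then $z$ lies in the kernel of $\mathbf L_{\gh}(0)$, and so $z=0$. Hence $\mathbf L_{\gh}(0)+\mathbf K$ is invertible.

Since $H^2\subset L^\infty$, for $t\in[-s_*,0]$ we have, in the unscaled norms,
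\[
\|\mathbf L_g(t)-\mathbf L_{\gh}(0)\|_{H^2\to L^2}\lesssim s_*+\|(h,eh)\|_{L^\infty}+\|e^2h(t)\|_{L^2}\lesssim s_*+c_*+\ep.
\]
We take these three numbers small. Then $\mathbf L_g(t)+\mathbf K$ is uniformly invertible, and we define $(\varphi,X)$ by $(\mathbf L_g(t)+\mathbf K)(\varphi,X)=Y$. The range of $\mathbf K$ vanishes on $\Sigma'$, so $\dv_gS=Y$ there.

Write $(\varphi,X)\circ\phi=\ep^2z$. The pulled back operator depends smoothly on $t$ and, by \eqref{sob}, satisfies the hypotheses of Lemma \ref{elllem}. So $z$ is $C^1$ and piecewise smooth, and $\wn{\nabla^{(2)}z}_m\lesssim\wn Y_m$. The claim follows because $S=\af\cdot(\ep\nabla z,\ep^2\pa_tz,\ep^2z)$ with continuous coefficients.
\end{proof}

We can now carry out one step of Newton's method. Let $0\le s''<s\le s_*$, and let $s'$ be the midpoint. Choose a cutoff $\theta(t,x)$ that equals $1$ on $W_{s'}$, is supported in $W_s$, and has $j$th derivatives of size $O((s-s'')^{-j})$.

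\begin{prop}\label{step}
Let $r=\theta\Fc(u)$. There is a $\delta u\in\Xc$ such that
\begin{gather}
|\delta u|_m\lesssim(s-s'')^{-m-d}\bigl(|r|_{m+d}+|u-u_0|_{m+d}|r|_d\bigr),\label{N3}\\
|\Fc(u)+\Fc'(u)\delta u|_{0,s''}\lesssim|\delta u|_d\,|r|_d.\label{N4}
\end{gather}
\end{prop}
\begin{proof}
Let $\chi(t)$ vanish near $\{t\le-s'\}$ and equal $1$ for $t\ge-s''$, with the same derivative bounds as $\theta$. By \eqref{bianchi} and \eqref{divT}, $[\Bc(u),\chi]r=\ep JY$, where
\[
Y=2\nabla^g_{\operatorname{grad}\chi}\Upsilon+(\Box_g\chi)\Upsilon-R^\dagger(\operatorname{grad}\chi,\cdot)+16\pi\vf^{-1}\chi'F_0V1_\Omega.
\]
In this formula $R$, $\Upsilon=\ep\Cc$ and $F_0$ are the components of $r$. The field $Y$ is piecewise smooth, it is supported in $-s'\le t\le-s''$, and it is a combination of $R$, $D\Cc$, $\ep\Cc$ and $F$. Let $S$ be given by Lemma \ref{divlem}, and put
\[
\tilde r=\chi r+(S^\dagger,0,0).
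\]
Then $\tilde r=0$ for $t\le-s'$, and $\tilde r=\Fc(u)$ on $W_{s''}$. On the set $\mathcal W=\{t<\tau+s'\}\subset I\times\Sigma'$, \eqref{BF} gives
\[
\Bc(u)\tilde r=\chi\,\Bc(u)r=0.
\]

Apply Proposition \ref{linprop} to the first and third components of $-\tilde r$, with $t_0=-s'$. Together with \eqref{tame}, this gives \eqref{N3} and
\[
\Fc'(u)\delta u+\tilde r=(R^\sharp,\Cc^\sharp,F^\sharp),\qquad \|(R^\sharp,F^\sharp)\|_2\lesssim|\delta u|_d|r|_d.
\]
Here $\Cc^\sharp$ is continuous, piecewise smooth, and zero for $t\le-s'$.

Now vary \eqref{BF} in the direction $\delta u$. The variation $\delta\Bc$ vanishes for $t\le-s'$, and $r=\Fc(u)$ on $W_{s'}$. Hence
\[
\Bc(u)(0,\Cc^\sharp,0)=-\Bc(u)(R^\sharp,0,F^\sharp)-(\delta\Bc)r\quad\text{on }\mathcal W.
\]
By \eqref{Bform} and \eqref{coef}, the right side is defined on all of $I\times\Sigma$, and it has the form $\Div\mathsf M+\ep f$ with $\wn{(\pa_t\mathsf M,f)}_0\lesssim|\delta u|_d|r|_d$. By Lemma \ref{wavelem}, the solution of this equation on $I\times\Sigma$ has energy $\Ec_0\lesssim|\delta u|_d|r|_d$, and it agrees with $\Cc^\sharp$ on $\mathcal W$. This proves \eqref{N4}.
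\end{proof}

\section{Existence of small self-gravitating liquid bodies}\label{exist}

We first need smoothing operators that respect the conditions on $\Gamma$.

\begin{lem}\label{smooth}
There are linear maps $\mathcal S_\Lambda:\Xc\to\Xc$, $\Lambda\ge1$, such that for all $m,j\ge0$
\[
|\mathcal S_\Lambda u'|_{m+j}\lesssim\Lambda^j|u'|_{m+d},\qquad |u'-\mathcal S_\Lambda u'|_m\lesssim\Lambda^{-j}|u'|_{m+j+d}.
\]
\end{lem}
\begin{proof}
Let $c(t)$ be the mean of $H'$ over $B$. Extend $H'-c$ from $B\setminus\Omega$ into $\Omega$ by a fixed extension operator, and add $c$ back. This gives a smooth function $H^e$ on $I\times\Sigma$ that equals $H'$ outside $\Omega$. With a fixed defining function $\varpi$ of $\Omega$, we can write
\[
H'=H^e+\varpi^2H^i1_\Omega,\qquad q'=\varpi q^i,
\]
where $H^i$ and $q^i$ are smooth on $I\times\overline\Omega$. Conversely, any smooth $(H^e,H^i,\eta',q^i)$ defines an element of $\Xc$.

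Let $\Delta$ be the Laplacian of the Riemannian metric for which the $D_a$ are orthonormal. Give these quadruples the norms
\[
\|((\ep^2-\Delta)H^e,H^i,\eta',q^i)\|_m.
\]
By \eqref{sob2}, Poincar\'e's inequality on $B$ and the elliptic estimate on $\Sigma$, the maps in both directions are uniformly bounded, with a loss of at most five derivatives each. We smooth $H^i,\eta',q^i$ by extension and mollification. We smooth $H^e$ by extension and mollification in $t$, together with the spectral projection onto $\{-\Delta\le\Lambda^2\}$. Both operations on $H^e$ commute with $\ep^2-\Delta$. The standard smoothing estimates now give the claim.
\end{proof}

\begin{thm}\label{main}
Let $(M,\gh)$ be a smooth, connected, oriented, globally hyperbolic vacuum spacetime with non-compact Cauchy surfaces, and let $\gamma$ be a unit speed timelike geodesic defined near $[0,T]$. Use the splitting of Lemma \ref{split}, and let $K\subset\Sigma_0$ be any compact neighbourhood of $o$. In either regime {\rm(I)} or {\rm(II)}, let $(\eta_0,q_0)$ be a Newtonian motion.

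Then for all sufficiently small $\ep>0$ there are a metric $g_\ep$ on $[0,T]\times K$ and smooth maps $\eta_\ep,q_\ep$ on $[0,T]\times\overline\Omega$ with the following properties.
\begin{enumerate}
\item[(i)] The liquid with flow lines $t\mapsto(t,\ep\eta_\ep(t,y))$, pressure $\ep^2q_\ep$ and density $\hat\rho(\lambda^2q_\ep)$, together with $g_\ep$, solves \eqref{EE}. The metric is $C^{1,1}$ and is smooth up to the free boundary from each side. The pressure is positive in the liquid and satisfies the Taylor sign condition.
\item[(ii)] For every $m$,
\[
\|(\eta_\ep-\eta_0,\ q_\ep-q_0)\|_{C^m([0,T]\times\overline\Omega)}\lesssim\ep.
\]
\item[(iii)] In the unscaled variables, $\|g_\ep-\gh\|_{W^{j,\infty}([0,T]\times K)}\lesssim\ep^{2-j}$ for $j=0,1,2$. Uniformly for bounded $y$,
\[
\ep^{-1}\pa_{x^i}(g_\ep-\gh)_{\alpha\beta}(t,\ep y)=-2\pa_iU(t,y)\,\delta_{\alpha\beta}+O(\ep).
\]
\end{enumerate}
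\end{thm}
\begin{proof}
Put $s_n=2^{-n}s_*$ and $\Lambda_n=2^{(3/2)^n}$. Given $u_n\in\Uc$, let $r_n$ and $\delta u_n$ be as in Proposition \ref{step} with $s=s_n$ and $s''=s_{n+1}$. Set
\[
u_{n+1}=u_n+\mathcal S_{\Lambda_n}\delta u_n.
\]

\noindent\underline{Growth of the high norms:}
Suppose $u_0,\dots,u_n\in\Uc$, and let $Y_n(m)=\ep+|u_n-u_0|_m$. By \eqref{N1}, $|r_n|_m\le C_m^{n+1}Y_n(m+d)$, and in particular $|r_n|_d\le C^{n+1}$. So \eqref{N3} gives $|\delta u_n|_m\le C_m^{n+1}Y_n(m+2d)$. By Lemma \ref{smooth},
\[
Y_{n+1}(m)\le C_m^{n+1}\Lambda_n^{3d}\,Y_n(m),\qquad m\ge3d.
\]
We have $Y_0=\ep$, $\prod_{j<n}\Lambda_j\le\Lambda_n^2$ and $C_m^{n^2}\lesssim\Lambda_n$. Hence, for every $m$,
\begin{equation}\label{high}
Y_n(m)\lesssim\ep\Lambda_n^{7d},\qquad |r_n|_m+|\delta u_n|_m\lesssim\ep\Lambda_n^{8d}.
\end{equation}

\noindent\underline{Decay of the error:}
We show by induction that, for a constant $C_*\ge1$,
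\begin{equation}\label{ind}
u_n\in\Uc,\qquad |\Fc(u_n)|_{0,s_n}\le C_*\ep\Lambda_n^{-40d}.
\end{equation}
Implicit constants below are independent of $C_*$ and $n$. For $n=0$, \eqref{ind} follows from \eqref{N1} if $C_*$ is large.

Assume \eqref{ind} up to $n$. Then $|r_n|_0\lesssim2^nC_*\ep\Lambda_n^{-40d}$. Interpolating with \eqref{high} at a sufficiently high index, and then using \eqref{N3}, we get for every $m$
\begin{equation}\label{low}
|r_n|_m\lesssim C_*\ep\Lambda_n^{-39d},\qquad |\delta u_n|_m+|\mathcal S_{\Lambda_n}\delta u_n|_m\lesssim C_*\ep\Lambda_n^{-31d}.
\end{equation}
Summing gives $|u_{n+1}-u_0|_{2d}\lesssim C_*\ep$. So $u_{n+1}\in\Uc$ if $C_*\ep$ is small. By \eqref{N4}, \eqref{N2}, \eqref{high} and Lemma \ref{smooth} with $j=68d$,
\begin{align*}
|\Fc(u_{n+1})|_{0,s_{n+1}}&\lesssim|\delta u_n|_d|r_n|_d+|\mathcal S_{\Lambda_n}\delta u_n|_d^2+|\delta u_n-\mathcal S_{\Lambda_n}\delta u_n|_d\\
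&\lesssim(C_*^2\ep+1)\,\ep\Lambda_n^{-60d}.
\end{align*}
Since $\Lambda_n^{-60d}=\Lambda_{n+1}^{-40d}$, the induction closes if we fix $C_*$ large and then take $\ep$ small.

\medskip\noindent\underline{The limit:}
By \eqref{low}, $u_n$ converges in every norm to some $u=(H,\eta_\ep,q_\ep)\in u_0+\Xc$, and $|u-u_0|_m\lesssim\ep$ for all $m$. By \eqref{ind}, $\Fc(u)=0$ on $W_0\supset[0,T]\times K$, so \eqref{EE} holds there.

Sobolev embedding gives (ii). Together with \eqref{taylor} and $q_\ep|_\Gamma=0$, this gives the sign conditions in (i). Applying \eqref{sob2} on balls covering $\Sigma$, we see that $\ep(H-H_0)$, $D(H-H_0)$ and $D^2(H-H_0)$ are uniformly $O(\ep)$. Part (iii) then follows from the formula for $H_0$, from (ii), and from the Lipschitz continuity of $\nabla U$.
\end{proof}

For a single body, a suitable Newtonian motion always exists. This gives a converse to the theorem of Ehlers and Geroch.

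\begin{cor}[Geodesic motion]\label{geo}
Let $(M,\gh)$, $\gamma$, $T$ and $K$ be as in Theorem \ref{main}, and fix an equation of state $\rho=\hat\rho(p)$. For all small $\ep$, the equations \eqref{EE} have a solution on $[0,T]\times K$ describing one liquid body of diameter comparable to $\ep$. The body stays within distance $O(\ep)$ of $\gamma$, and $\|g_\ep-\gh\|_{C^1}\lesssim\ep$.
\end{cor}
\begin{proof}
We apply the theorem in regime (I) to Dirichlet's ellipsoids. Let $\Omega$ be the unit ball, let $\varrho=\hat\rho(0)$, and try
\[
\eta_0=\mathsf A(t)y,\qquad q_0=\tfrac12\varrho\,\mathsf q(t)(1-|y|^2),\qquad \det\mathsf A=1.
\]
Inside a homogeneous ellipsoid, $\nabla U(z)=\mathsf B(\mathsf A)z$, where $\mathsf B$ is smooth, symmetric and positive definite with trace $4\pi\varrho$ \cite[Ch.~3]{Ch}. So \eqref{EP} becomes
\[
\ddot{\mathsf A}=\mathsf q\,\mathsf A^{-\mathsf T}-(\mathsf B+E)\mathsf A,
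\]
in which $\mathsf q$ is the Lagrange multiplier for $\det\mathsf A=1$. Take $\mathsf A(0)=\mathrm{Id}$ and $\dot{\mathsf A}(0)=0$.

The multiplier does no work, and $\mathsf B+E$ is bounded. Hence $|\mathsf A|^2+|\dot{\mathsf A}|^2$ grows at most exponentially, and the solution exists near $[0,T]$. The antisymmetric part of $\mathsf A^{\mathsf T}\dot{\mathsf A}$ is conserved, so $\mathsf L=\dot{\mathsf A}\mathsf A^{-1}$ is symmetric. Differentiating $\tr\mathsf L=0$ and using $\tr E=0$ gives
\[
\mathsf q\,|\mathsf A^{-1}|^2=4\pi\varrho+\tr\mathsf L^2>0.
\]
Thus \eqref{taylor} holds.
\end{proof}

\begin{cor}[Binaries]\label{binary}
For every equation of state $\rho=\hat\rho(p)$ and every $n$, there is a solution of \eqref{EE} in which two disjoint liquid bodies complete $n$ nearly circular orbits around each other.
\end{cor}
\begin{proof}
Lichtenstein \cite{Li} constructed rigidly rotating equilibria consisting of two homogeneous Newtonian liquid bodies at any sufficiently large separation. As the separation grows, the bodies approach balls and the angular velocity $\omega_*$ tends to zero. In each body,
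\[
q_0=\text{const}-\varrho\bigl(U-\tfrac12\omega_*^2(y_1^2+y_2^2)\bigr).
\]
For large separation this function is superharmonic, and its gradient does not vanish on the boundary. So \eqref{taylor} holds. The boundary is a regular level set of $q_0\in C^{1,\alpha}$, and the potential of a $C^{k,\alpha}$ domain is $C^{k+1,\alpha}$ up to the boundary. By induction the boundary is smooth. Now apply Theorem \ref{main} on Minkowski space, in regime (I), with $T>2\pi n/\omega_*$.
\end{proof}

\begin{rem}
(i) On Minkowski space in regime (II), the metric $\ep^{-2}g_\ep$ is a perturbation of $-c^2dt^2+dy^2$ with $c=\ep^{-1}$. The theorem then says that every smooth compressible Euler--Poisson motion satisfying \eqref{taylor} is a limit of relativistic solutions as $c\to\infty$. These solutions are defined for $|y|\le Lc$, with $L$ any fixed number.

(ii) The time slices of our solutions satisfy the Einstein constraints and the compatibility conditions of all orders at the free boundary.

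(iii) The theorem constructs well-prepared solutions on compact regions. It does not describe the evolution of arbitrary nearby data or the behaviour at spatial infinity, and the admissible range of $\ep$ depends on $T$ and $K$.
\end{rem}

\appendix

\section{Elliptic systems}\label{ell}

In both appendices we commute with a finite family $\mathcal Z$ of vector fields. It consists of $\pa_t$, the fields $(1-\theta_B)\nabla_a$, where $\theta_B\in C_c^\infty(B)$ equals $1$ near $\overline\Omega$, and fixed time-independent fields supported in $B$ and tangent to $\pa\Omega$. We choose the last of these so that $\mathcal Z$ spans all directions outside a collar of $\Gamma$, and spans them together with $\pa_\nu$ in the collar. A product of $|\beta|$ fields from $\mathcal Z$ is written $Z^\beta$.

\begin{lem}\label{elllem}
For $t$ in a subinterval of $I$, let
\[
\mathbf Lz=\af^{ab}\nabla_a\nabla_bz+\af\cdot(\ep\nabla z,\ep^2z,1_B\nabla z)+\ep^2\mathbf Kz.
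\]
Assume that $\af^{ab}$ is scalar and uniformly positive definite, that the factor of $1_B\nabla z$ has compact support in $B$, and that $\mathbf K$ is a fixed finite rank operator with smooth kernel. Suppose that
\[
\|\nabla^{(2)}z\|_{L^2}\lesssim\|\mathbf L(t)z\|_{L^2}\quad\text{for all }z\in H^2(\Sigma).
\]
If $z$ is smooth in $t$ with values in $H^2(\Sigma)$, and $\mathbf Lz$ is piecewise smooth, then $z$ is $C^1$ and piecewise smooth, and $\wn{\nabla^{(2)}z}_m\lesssim\wn{\mathbf Lz}_m$ on that interval.
\end{lem}
\begin{proof}
The flows of the spatial fields in $\mathcal Z$ preserve each side of $\pa\Omega$. Difference quotients along them show inductively that $Z^\beta z(t)\in H^2(\Sigma)$.

Apart from the contribution of $\mathbf K$, the commutator $[\mathbf L,Z^\beta]z$ is a combination of $\nabla^{(2)}Z^{\beta'}z$ and $1_B\nabla Z^{\beta'}z$ with $|\beta'|<|\beta|$, and the factors are $O(\ell_{|\beta|-|\beta'|})$. The contribution of $\mathbf K$ is bounded by the norms $\ep^2\|\pa_t^jz\|_{L^2}$ with $j<|\beta|$. By \eqref{sob}, \eqref{coef} and induction,
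\[
\sum_{|\beta|\le m}\ell_{m-|\beta|}\|\nabla^{(2)}Z^\beta z(t)\|_{L^2}\lesssim\wn{\mathbf Lz}_m.
\]
On each side of $\Gamma$ in the collar, the equation expresses $\pa_\nu^2z$ through $\mathbf Lz$, $\nabla Zz$ and lower order terms. Induction on the number of normal derivatives gives piecewise smoothness and the estimate. Finally, a piecewise smooth $H^2$ function is $C^1$.
\end{proof}

\section{Linear wave equations}\label{wave}

We treat two problems together:
\begin{enumerate}
\item[(G)] $\mathcal O=\Sigma$, $\mu=\ep$ and $b=0$;
\item[(L)] $\mathcal O=\Omega$, $\mu=\lambda$, and $b$ is a uniformly positive coefficient on $\Gamma$.
\end{enumerate}
Let $\mathcal A^{\alpha\beta}$ be a symmetric matrix of scalar coefficients, with $\mathcal A^{00}$ uniformly negative and $\mathcal A^{ab}$ uniformly positive definite. In case (G) we take $\mathcal A=A$. Put $D^\mu=(\mu\pa_t,\nabla)$ and $X=\mathcal AD^\mu z+\mathsf M$. The problem is
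\begin{equation}\label{W}
\begin{aligned}
\mu\pa_tX^0+\dv_{dy}(X^aD_a)&=\mu f+P&&\text{in }I\times\mathcal O,\\
\nu_aX^a+\pa_t(b\,\pa_tz)&=0&&\text{on }\Gamma,\text{ in case (L) only.}
\end{aligned}
\end{equation}

\begin{lem}\label{wavelem}
Let $\mathsf M,P,f$ be piecewise smooth and vanish for $t\le t_0$, where $t_0>-s_*$, and let $P$ be supported in $I\times B$. Then \eqref{W} has a unique continuous, piecewise smooth solution that vanishes for $t\le t_0$. It satisfies
\[
\Ec_m[z](t):=\wn{(D^\mu z,\mu z,1_Bz)}_{m,t}\lesssim\int_{t_0}^t\wn{(\pa_t\mathsf M,\pa_tP,f)}_{m,t'}\,dt'.
\]
In case (G) the same holds with a term $\ep\af\cdot(Dz,\ep z)$ added to the equation. Moreover, for $0\le s\le s_*$, a continuous, piecewise smooth solution of the homogeneous equation {\rm(G)} on $\{t<\tau+s\}$ that vanishes for $t\le t_0$ vanishes on that set.
\end{lem}
\begin{proof}
\underline{Basic estimate:}
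We allow an extra boundary source $\mathsf b$ in case (L). The weak form of the problem is
\begin{equation}\label{weak}
\int_{\mathcal O}\bigl(X^a\nabla_az'-\mu\pa_tX^0z'+(\mu f+P)z'\bigr)+\int_{\pa\Omega}\pa_t(b\,\pa_tz+\mathsf b)z'=0,\qquad z'\in H^1(\mathcal O).
\end{equation}
Define
\[
\mathsf E=\frac12\int_{\mathcal O}\bigl(-\mathcal A^{00}|\mu\pa_tz|^2+\mathcal A^{ab}\nabla_az\nabla_bz\bigr)+\frac12\int_{\pa\Omega}b|\pa_tz|^2,\qquad \mathsf e[z](t)=\sup_{t'\le t}\mathsf E(t')^{1/2}.
\]
Integration in time gives $\mu\|z\|_{L^2}\lesssim\mathsf e$, and in case (L) also $\|z\|_{L^2(\pa\Omega)}\lesssim\mathsf e$. So $\|z\|_{L^2(B\cap\mathcal O)}\lesssim\mathsf e$, by \eqref{sob} in case (G) and by Poincar\'e's inequality in case (L).

Take $z'=\pa_tz$ in \eqref{weak}. The two terms $\pm\mu\mathcal A^{0a}\pa_tz\,\nabla_a\pa_tz$ cancel, and we obtain
\[
\frac d{dt}\Bigl(\mathsf E+\int_{\mathcal O}(\mathsf M^a\nabla_az+Pz)\Bigr)\lesssim\mathsf e^2+\mathsf e\,\mathsf d,\qquad \mathsf d=\|(\pa_t\mathsf M,\pa_tP,f)\|_{L^2}+\|\pa_t\mathsf b\|_{L^2(\pa\Omega)}.
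\]
Since $\|(\mathsf M,P)(t)\|_{L^2}\le\int_{t_0}^t\mathsf d$, Gronwall's inequality gives $\mathsf e(t)\lesssim\int_{t_0}^t\mathsf d$.

\medskip\noindent\underline{Tangential derivatives:}
We may differentiate \eqref{weak} in $t$. For a spatial $Z\in\mathcal Z$, we may also replace $z'$ by $-Zz'-(\dv Z)z'$ and integrate by parts. This creates no interface terms, because $Z$ is tangent to $\pa\Omega$. The term $X^a(\nabla_a\dv Z)z'$ is assigned to $P$ inside $B$ and to $\mu f$ outside, where $\nabla\dv Z=O(\ep^2)$.

It follows that $Z^\beta z$ solves \eqref{weak} with new sources. These consist of $Z$-derivatives of the old sources of order at most $|\beta|$, of terms $D^\mu Z^{\beta'}z$ in $\mathsf M$, $P$ and $f$, and of terms $\pa_tZ^{\beta'}z$ in $\mathsf b$, where $|\beta'|<|\beta|$. By \eqref{coef}, the factors of these last terms and their time derivatives are $O(\ell_{|\beta|-|\beta'|-1})$. The word $\pa_tZ^{\beta'}$ has length at most $|\beta|$. So the basic estimate and Gronwall's inequality give
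\[
\sum_{|\beta|\le m}\ell_{m-|\beta|}\,\mathsf e[Z^\beta z](t)\lesssim\int_{t_0}^t\wn{(\pa_t\mathsf M,\pa_tP,f)}_{m,t'}\,dt'.
\]

\noindent\underline{Normal derivatives:}
On each side of $\Gamma$ in the collar, the equation gives
\[
\pa_\nu^2z=\af\cdot(D^\mu Zz,D^\mu z,\db\mathsf M,P,f).
\]
Induction on the number of normal derivatives bounds $\Ec_m[z](t)$ by the tangential energy plus $\wn{\mathsf M}_{m,t}+\wn{(P,f)}_{m-1,t}$. Integration in time bounds these two terms by the right side of the claimed estimate.

\medskip\noindent\underline{Existence and uniqueness:}
Galerkin approximations to \eqref{weak} satisfy the above estimates with $\mathcal Z$ replaced by $\{\pa_t\}$. They yield a solution in $C^\infty(I,H^1(\mathcal O))$, which is unique by the basic estimate.

Suppose that all time derivatives of $z$ are piecewise $H^j$. Then $z(t)$ solves an elliptic Neumann or transmission problem with piecewise $H^{j-1}$ source and $H^{j-1/2}(\pa\Omega)$ data. So it is piecewise $H^{j+1}$, and the same follows successively for its time derivatives. Hence $z$ is piecewise smooth. A term $\ep\af\cdot(Dz,\ep z)$ is handled by placing it in $f$ and iterating.

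For the last assertion, multiply by $\pa_tz$ and integrate over $\{t\le\min(t_1,\tau+s)\}$. The terms on $\Gamma$ cancel, because $\pa_tz$ and $\nu_aA^{a\beta}D_\beta z$ are continuous. Since $g$ is uniformly close to $\gh$, the graph of $\tau+s$ is spacelike and $\pa_t$ is timelike, so the flux through the graph is nonnegative. Gronwall's inequality in $t_1$ completes the proof.
\end{proof}

\end{document}
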